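# Hecke eigensheaves for local systems with arbitrary wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in characteristic $p$, where $p$ does not divide the order of the Weyl group. We prove that every $\ell$-adic $\check G$-local system on an affine curve, however wildly ramified, is the eigenvalue of a nonzero perverse Hecke eigensheaf on the stack of $G$-bundles with some finite level structure. We realize the local system as a degeneration of an unramified one in characteristic zero, and we show that the Euler characteristic of the first Whittaker coefficient survives the degeneration.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p>0$, and let $\ell\neq p$. Let $X/k$ be a smooth projective connected curve, $S\subset X$ a nonempty finite set, and $U=X\setminus S$. Let $G$ be a connected reductive group with Weyl group $W$ and dual group $\check G$. A $\check G$-local system on $U$ is a continuous homomorphism $\sigma:\pi_1(U)\to\check G(\mathsf E)$ with $\mathsf E/\mathbb Q_\ell$ finite.

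Let $\mathrm{Bun}_{G,nS}$ be the stack of $G$-bundles on $X$ trivialized over the divisor $nS$. All complexes on stacks are bounded and constructible on each open substack of finite type. For a finite set $I$ and $V\in\mathrm{Rep}(\check G^I)$, let $H_{I,V}$ be the Hecke functor with legs in $U^I$. A *Hecke eigensheaf* for $\sigma$ is a $\overline{\mathbb Q}_\ell$-complex $F$ with isomorphisms
$$H_{I,V}(F)\simeq F\boxtimes V_\sigma .$$
They must be functorial in $V$ and compatible with the unit, with composition of Hecke functors, and with permutation and fusion of legs.

The basic existence conjecture of the ramified geometric Langlands program says that such a sheaf exists for a suitable level structure (see [Fr], [KY]). We prove it when $p\nmid|W|$.

**Theorem A.** *Assume $p\nmid|W|$. For every $\check G$-local system $\sigma$ on $U$ there are an integer $n$ and a nonzero perverse Hecke eigensheaf for $\sigma$ on $\mathrm{Bun}_{G,nS}$.*

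There is no condition on the ramification of $\sigma$, on its monodromy group, on the genus, or on the number of points. We do not bound $n$, and we claim neither uniqueness nor a Frobenius structure.

### Previous results

*Unramified systems.* Gaitsgory and Raskin [GR] proved the $\ell$-adic geometric Langlands equivalence in characteristic zero. In characteristic $p$ they proved it for $GL_n$, and for general $G$ over a union of components of the stack of local systems. Preprints of OpenAI [O1] obtain all components, under hypotheses on $p$.

*Tame systems.* Drinfeld treated unipotent monodromy in rank 2, and Heinloth [He] in rank at most 3. The strongest results we know are in [O2, O3]. They assume $k=\overline{\mathbb F}_p$, genus at least 2, and Zariski-dense $\sigma$ with tame unipotent local monodromy. They cover simple simply connected $G$ with regular unipotent monodromy at one point, and $SL_n$ with $p>n$ at several points. In those cases they also obtain the precise (Borel) level. For D-modules with regular singularities, see Færgeman [Fa].

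*Wild systems.* Apart from tori, eigensheaves were known for special families, chiefly rigid local systems on $\mathbb P^1$ such as Kloosterman and hypergeometric sheaves [HNY, Yu, KY]. To our knowledge Theorem A is new even for $GL_n$, and even for general tame $\sigma$.

### Method

Our plan resembles the one by which Lysenko [Ly] constructs eigensheaves for $GSp_4$. He takes a known eigensheaf attached to an auxiliary curve. He transports it by a functor whose compatibility with Hecke operators is a local statement. He then detects nonvanishing by the first Whittaker coefficient.

His functor is theta-lifting, and his setting is unramified. Our auxiliary curve lives in characteristic zero and degenerates to a very singular curve, whose singularities carry the ramification. Our functor is nearby cycles.

Fix a complete algebraically closed nonarchimedean field $K$ of characteristic zero, with residue field $k$ and $|K^\times|=\mathbb R_{>0}$. Let $O$ be its valuation ring.

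**Definition.** A *degeneration* is a triple $(\mathcal Y,\mathcal U,\sigma)$ as follows.

1. $\mathcal Y$ is a flat projective curve over $O$, with $\mathcal Y_K$ smooth and connected and $\mathcal Y_k$ reduced. Its relative dualizing sheaf $\omega$ is an ample line bundle.
2. $\mathcal U\subset\mathcal Y$ is open and smooth over $O$, and $\mathcal U_k$ is dense in $\mathcal Y_k$.
3. $\sigma$ is a $\check G$-local system on $\mathcal Y_K\cup\mathcal U$.

The stack $\mathcal B=\mathrm{Bun}_G(\mathcal Y)$ is smooth over $O$. Let $\Psi$ be its nearby cycle functor. In §2.2 we define an integer $m(F)$, the Euler characteristic of the first Whittaker coefficient.

**Theorem B.** *Let $G$ be adjoint with $p\nmid|W|$, and let $(\mathcal Y,\mathcal U,\sigma)$ be a degeneration. Every Hecke eigensheaf $F$ for $\sigma$ on $\mathcal B_K$ satisfies $m(\Psi F)=m(F)$.*

Specialization of eigensheaves is used in [GR, O1, O2]. The difficulty is that $\Psi F$ could vanish. The nonvanishing proof in [O2] uses that the global nilpotent cone has half the dimension of the cotangent bundle. We have no such bound for our singular curves.

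Instead we study $F$ on concentric $p$-adic balls around the bundle $\rho(\omega)$. On each ball, the Fourier transform of the nearby cycles is supported on nilpotent Higgs fields (§5). Kostant's theorem then shows that the Whittaker coefficient does not change as the radius grows from 0 to 1 (§§6–7). This imitates the use of shrinking compact subgroups by Rodier and Mœglin–Waldspurger [Ro, MW]. It is also guided by the microlocal view of Whittaker coefficients in [FR, NT].

Until §8.2, $G$ is a nontrivial adjoint group with $p\nmid|W|$, taken split over $O$. Fix $T\subset B=TN$, with simple roots $\Delta$. Let $\rho$ be the sum of the fundamental coweights, and $\mathfrak g=\bigoplus\mathfrak g_i$ the grading it defines.

## 2. Preliminaries

### 2.1. Nearby cycles

Schemes over $O$ are separated and finitely presented. Let $j:Z_K\to Z$ be the generic fibre. By [HS, Theorem 4.1, Corollary 4.2], $j^*$ is an equivalence from universally locally acyclic (ULA) complexes on $Z/O$ to constructible complexes on $Z_K$. Its inverse is $Rj_*$.

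Put $\Psi\mathcal G=(Rj_*\mathcal G)|_{Z_k}$. This functor is perverse t-exact [HS, §6]. It commutes with smooth pullback, proper pushforward, external products, reduction of coefficients, and tensoring with local systems on $Z$. In particular it extends to stacks.

**Lemma 1.** *For a degeneration, $\Psi$ takes eigensheaves for $\sigma|_{\mathcal Y_K}$ to eigensheaves for $\sigma|_{\mathcal U_k}$.*

*Proof.* The Satake sheaves, with their convolution and fusion structure, exist over $\mathcal U^I$ and are ULA. This is local on the curve; see [GR, §§4, 6]. Let $\mathcal F=Rj_*F$. A Hecke functor is the proper pushforward of a complex that is smooth-locally an external product with a Satake sheaf. So $H_{I,V}(\mathcal F)$ is ULA over $O$, as is $\mathcal F\boxtimes V_\sigma$.

Since $j^*$ is fully faithful on ULA complexes, the eigen-isomorphisms extend uniquely over $O$, with all their compatibilities. Restrict them to the special fibre. ∎

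### 2.2. The Whittaker number

Let $Y$ be a reduced connected projective curve over an algebraically closed field, with ample invertible dualizing sheaf $\omega$. Then $H^1(Y,\omega^i)=0$ for $i\geq2$.

Consider the stack of $B$-bundles whose induced $T$-bundle is identified with $\rho(\omega)$. It is a gerbe with connected unipotent stabilizers over
$$A_1=H^1(Y,\omega)^\Delta=\mathbb A^\Delta .$$
Hence a complex $F$ on $\mathrm{Bun}_G(Y)$ restricts to a $T$-equivariant complex $F|_{A_1}$.

Here $T=\mathbb G_m^\Delta$ acts coordinatewise. So the Grothendieck group of equivariant complexes has as a basis the constant sheaves on the coordinate subspaces $\mathbb A^J$, for $J\subset\Delta$. Define $m(F)$ to be the coefficient of $J=\varnothing$ in the class of $F|_{A_1}$. Equivalently,
$$m(F)=\sum_{J\subset\Delta}(-1)^{|J|}\chi(F_{e_J}),$$
where $e_J$ is the indicator vector of $J$.

Integration against a nondegenerate character kills the basis elements with $J\ne\varnothing$. Stalks and costalks have equal Euler characteristics. Therefore $\pm m(F)$ is the Euler characteristic of the first Whittaker coefficient $\mathrm{coeff}(F)$.

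**Proposition 2** (Gaitsgory–Raskin, Færgeman–Raskin). *Let $Y/K$ be a smooth projective connected curve of genus at least 2, and let $\sigma$ be a Zariski-dense $\check G$-local system on $Y$. There is a perverse eigensheaf $F$ for $\sigma$ with $m(F)=\pm1$.*

*Proof.* By [GR, Main Theorem 1.3.9, §1.2 and §2], there is a $\mathrm{QCoh}(\mathrm{LS}^{\rm restr}_{\check G})$-linear equivalence
$$\mathrm{Shv}_{\rm Nilp}(\mathrm{Bun}_G)\simeq\mathrm{IndCoh}_{\rm Nilp}(\mathrm{LS}^{\rm restr}_{\check G})$$
that takes $\mathrm{coeff}$ to global sections. Let $F$ correspond to the direct image of $\overline{\mathbb Q}_\ell$ from the point $\sigma$. Then $F$ has the eigen-property, and $\mathrm{coeff}(F)$ is one-dimensional.

The stack of local systems is formally smooth at $\sigma$, with finite stabilizer, so this object is compact. By [GR, Theorem 1.1.7], $F$ is compact in $\mathrm{Shv}(\mathrm{Bun}_G)$, hence constructible.

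Finally, the Whittaker-normalized eigensheaf of a Zariski-dense local system is perverse up to shift [FR, §11]. That result is stated for D-modules. It applies here through the Lefschetz principle and the Riemann–Hilbert correspondence, as in [GR, §2]. ∎

### 2.3. Lie theory

Since $p\nmid|W|$, the prime $p$ is odd and very good. So $\mathfrak g_k$ has a nondegenerate invariant form $\kappa$. Kostant's theorem also holds [Ri, §3.2], in the following form.

**(K)** Let $f\in\mathfrak g_{-1}$ have all its root components nonzero. There is a graded subspace $\mathfrak v\subset\mathfrak b$ such that the action map $N\times(f+\mathfrak v)\to f+\mathfrak b$ is an isomorphism. The only nilpotent element of $f+\mathfrak v$ is $f$.

**Lemma 3.** *Let $\varphi\in\mathfrak g_k[[t]]$ with $\varphi(0)$ not nilpotent. After conjugating $\varphi$ by $G(k[[t]])$, there is a cocharacter $\lambda$ of $T$, with weight spaces $\mathfrak g(j)$, such that:*

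1. *$\varphi\in\mathfrak g(0)[[t]]$;*
2. *$\operatorname{ad}\varphi$ is invertible on $\mathfrak g(j)[[t]]$ for $j\ne0$;*
3. *$\kappa(\varphi(0),d\lambda)\neq0$.*

*Proof.* Take the Jordan decomposition $\varphi(0)=x_s+x_n$, with $0\ne x_s\in\mathfrak t$. Let $\Phi_s$ be the set of roots whose differential kills $x_s$. Conjugating by the centralizer of $x_s$, we may assume that $x_n$ is a sum of root vectors for $\Phi_s$.

The reflections in $\Phi_s$ generate a group $W_s$ that fixes $x_s$. Choose a cocharacter $\mu$ with $\kappa(x_s,d\mu)\neq0$, and put $\lambda=\sum_{w\in W_s}w\mu$. Then $\lambda$ is orthogonal to $\Phi_s$, and
$$\kappa(\varphi(0),d\lambda)=|W_s|\,\kappa(x_s,d\mu)\ne0 .$$

Thus $\varphi(0)$ lies in $\mathfrak g(0)$ and acts invertibly on each $\mathfrak g(j)$ with $j\neq0$. We can therefore conjugate away the components of $\varphi$ outside $\mathfrak g(0)$, one power of $t$ at a time. ∎

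## 3. Every local system comes from a degeneration

The idea of lifting a wild cover at the price of a singular special fibre goes back to Garuti [Ga]. We need a version with infinite monodromy, an unramified generic fibre and a Gorenstein model.

**Proposition 4.** *Given a $\check G$-local system on $U$, there is a degeneration $(\mathcal Y,\mathcal U,\sigma)$ with $\mathcal U_k=U\sqcup U$, such that $\sigma$ is the given system on each copy of $U$ and is Zariski-dense on $\mathcal Y_K$.*

*Proof.* Choose a compact open subgroup $\Gamma\subset\check G(\mathsf E)$ containing the monodromy, and regard the system as a $\Gamma$-torsor. The group $\Gamma$ is topologically finitely generated. It has a basis of open normal subgroups $\Gamma_1\supset\Gamma_2\supset\cdots$ such that $\Gamma_1$ is pro-$\ell$ and each $\Gamma_i/\Gamma_{i+1}$ is a simple $\mathbb F_\ell[\Gamma/\Gamma_1]$-module. There are only finitely many such simple modules.

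**Step 1: an affine lift.** Lift $U$ to a smooth affine curve $\mathcal V/O$. We may replace $\mathcal V$ by any connected affine étale neighbourhood with the same special fibre.

Finite étale covers of $U$ extend to the henselization of $\mathcal V$ along $U$, hence to some such neighbourhood. So we may assume that the $\Gamma/\Gamma_1$-torsor extends to $\mathcal V$. Each simple module then gives a local system $L$ on $\mathcal V$. The groups $H^1(U,L)$ are finite, so we may also assume that every map $H^1(\mathcal V,L)\to H^1(U,L)$ is surjective.

We have $L=Rj_*j^*L$, and $\mathcal V_K$ is an affine curve. Hence
$$H^2(\mathcal V,L)=H^2(\mathcal V_K,L)=0 .$$

Suppose that the $\Gamma/\Gamma_i$-torsor has been extended to $\mathcal V$. It lifts to $\Gamma/\Gamma_{i+1}$ because $H^2$ vanishes. By surjectivity on $H^1$, the lift can be chosen to restrict to the given lift on $U$. By induction the $\Gamma$-torsor extends to $\mathcal V$.

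**Step 2: closing the punctures.** Let $C$ be the smooth compactification of $\mathcal V_K$. Let $\mathfrak U\subset C^{\rm an}$ be the affinoid generic fibre of the completion of $\mathcal V$. Fix a generator of $\widehat{\mathbb Z}(1)$. The local monodromies $\gamma_1,\dots,\gamma_r\in\Gamma$ at the punctures satisfy a surface relation
$$[a_1,b_1]\cdots[a_g,b_g]\,\gamma_1\cdots\gamma_r=1 .$$

Invert this relation, and insert trivial commutators $[h,1]$ for $h$ in a finite set of topological generators of $\Gamma$. By Riemann existence we get a second curve $C'/K$ with $r$ punctures. It carries a torsor with monodromy group $\Gamma$ and local monodromies $\gamma_i^{-1}$. (A second curve with inverse monodromy also appears in [O2].)

Around each puncture of $C$ and $C'$ choose a small open disc $|t|<1$. Take these discs disjoint from each other and from $\mathfrak U$. If they are small enough, the $\Gamma/\Gamma_1$-torsor is trivialized on each punctured disc by some root $t^{1/e}$. The remaining structure group is pro-$\ell$.

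A connected Galois cover of a closed annulus of degree prime to $p$ is a Kummer cover [Be1, Theorem 6.3.5]. Exhaust the punctured disc by annuli. It follows that on the whole punctured disc, the $\Gamma$-torsor is induced from the tower of roots of $t$ by the local monodromy.

Fix $\epsilon\in K$ with $0<|\epsilon|<1$. Remove the discs $|t|\le|\epsilon|$, and glue corresponding open annuli of $C$ and $C'$ by $tt'=\epsilon$. This inverts the Kummer tower, so the torsors glue.

The result is a smooth proper connected analytic curve, hence a projective curve $Y_0$ [FM]. By GAGA for finite covers, $Y_0$ carries a $\Gamma$-torsor with monodromy group $\Gamma$. It contains $\mathfrak U$ with its original torsor.

**Step 3: a model.** Every affinoid domain of a projective curve has the form $\{|h|\le1\}$ for a rational function $h$ [FM, Théorème 1]. Choose such an $h$ for $\mathfrak U\subset Y_0$. Let $h:\mathcal Y_0\to\mathbb P^1_O$ be the normalization of $\mathbb P^1_O$ in $Y_0$.

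By the Grauert–Remmert finiteness theorem [BGR, §6.4], this map is finite and flat, and the special fibre is reduced. The completed affine charts are the rings of power-bounded functions on $\{|h|\leq 1\}$ and $\{|h|\geq1\}$.

So $\mathcal U_0=h^{-1}(\mathbb A^1_O)$ has the same completion as $\mathcal V$. It is smooth, and its special fibre $U$ is dense in $\mathcal Y_{0,k}$. The torsors on its generic fibre and on its completion agree over $\mathfrak U$. They glue to a torsor on $\mathcal U_0$ by Beauville–Laszlo.

**Step 4: a Gorenstein double cover.** Let $\omega_0$ be the dualizing sheaf of $\mathcal Y_0/O$. Duality for the finite flat map $h$ gives $\mathcal End(\omega_0)=\mathcal O$.

By lifting a divisor, choose a line bundle $\mathcal A$ on $\mathcal Y_0$ with $\mathcal A|_U\simeq\omega_U$. Put $\mathcal M=\omega_0\otimes\mathcal A^{-1}$. After twisting $\mathcal A$ by a high power of $h^*\mathcal O(1)$, we may assume that:

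- $\mathcal A$ is ample and $\mathcal M_K^{-2}$ is very ample;
- there is a map $\theta:\mathcal M\to\mathcal O$ that is an isomorphism along $U$.

For $s\in p\cdot\mathrm{Hom}(\mathrm{Sym}^2\mathcal M,\mathcal O)$, make $\mathcal O\oplus\mathcal M$ into an algebra by
$$a\cdot b=s(a,b)+\theta(a)\,b\qquad(a,b\in\mathcal M).$$
This product is commutative and associative on the generic fibre, where $\mathcal M$ is invertible. By flatness it is so everywhere. Let $\mathcal Y$ be the relative spectrum.

The possible discriminants $\theta^2+4s$ are Zariski-dense in $H^0(Y_0,\mathcal M_K^{-2})$. Choose one with simple zeros. Then $\mathcal Y_K$ is smooth and connected.

Over $U$ the equation of the cover is $y^2=\theta y$, so the cover splits as $U\sqcup U$. The curve $\mathcal Y_k$ is finite and flat over $\mathbb P^1_k$ and generically reduced, hence reduced.

The dualizing sheaf of $\mathcal Y$ is $\mathcal Hom(\mathcal O\oplus\mathcal M,\mathcal M)\otimes\mathcal A$. Multiplying the projection onto $\mathcal M$ by $(c,a)\in\mathcal O\oplus\mathcal M$ gives the element
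$$(a,\;c+\theta(a))\in\mathcal M\oplus\mathcal End(\mathcal M).$$
This map is bijective, so the projection is a free generator. Hence $\omega$ is the pullback of $\mathcal A$, an ample line bundle.

Let $\mathcal U$ be the smooth locus of the preimage of $\mathcal U_0$, and pull back the torsor. Its monodromy on $\mathcal Y_K$ has index at most 2 in $\Gamma$, so it is Zariski-dense. ∎

## 4. Oscillatory integrals in mixed characteristic

Write $\mathrm{AS}(h)$ for the Artin–Schreier sheaf of a function $h$ on a $k$-scheme. We use the following observation three times.

**Translation principle.** Let $\mathcal G$ be a complex on $Z_K$ and let $x\in Z(k)$. Let $\tau$ be a smooth map to $Z$ from a neighbourhood of $x\times\mathbb A^1_k$ in $Z\times\mathbb A^1$. Suppose that $\tau$ contracts $x\times\mathbb A^1_k$ to $x$, and that $\Psi(\tau^*\mathcal G)\simeq\Psi\mathcal G\boxtimes\mathrm{AS}$. Then $(\Psi\mathcal G)_x=0$.

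Indeed, restrict to $x\times\mathbb A^1_k$. The constant complex with value $(\Psi\mathcal G)_x$ is then isomorphic to its twist by $\mathrm{AS}$, so it is zero.

Next we recall the degeneration of Kummer covers to Artin–Schreier covers [SOS]. Let $\pi=\zeta_p-1$. Choose Kummer sheaves $\mathcal K_n$ of order $p^n$ on $\mathbb G_{m,K}$ with $\mathcal K_n^{\otimes p}=\mathcal K_{n-1}$, and extend them by zero. The binomial theorem gives
$$(1+\pi y)^p=1+\pi^pP_1(y),\qquad (1+\pi^pw)^{p^{n-1}}=1+p^{n-1}\pi^pP_2(w).$$
Here $P_1$ and $P_2$ have coefficients in $O$, and they reduce to $y^p-y$ and $w$. With a suitable choice of additive character, we conclude:

**(AS)** For a function $h$ on $Z$, the sheaf $\mathcal K_n(1+p^{n-1}\pi^ph)$ extends to a local system on an étale neighbourhood of $Z_k$, with special fibre $\mathrm{AS}(\bar h)$.

### 4.1. The Whittaker integral

On $A_1=\mathbb A^\Delta_O$ put $f=\sum_\alpha x_\alpha$. Let $Z$ be an $O$-scheme with a $T$-action, and let $q:A_1\times Z\to Z$ be the projection. For a complex $\mathcal G$ on $(A_1\times Z)_K$ define
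$$\mathrm{Wh}(\mathcal G)=q_!\Big(\mathcal G\otimes\bigotimes_\alpha\mathcal K_1(1+\pi^px_\alpha)\Big).$$

**Lemma 5.** *If $\mathcal G$ is $T$-equivariant, then $\Psi\,\mathrm{Wh}(\mathcal G)\simeq q_!(\Psi\mathcal G\otimes\mathrm{AS}(f))$.*

*Proof.* Extend the integrand by zero to $(\mathbb P^1)^\Delta\times Z$. By properness and (AS), it suffices to show that its nearby cycles vanish at each point where some $x_\alpha=\infty$.

Near such a point put $y=1/x_\alpha$. Let $\tau(\cdot,s)$ be the action of $1+s(y+\pi^p)$ through the $\alpha$-th factor of $T$. Where $y=0$ in the special fibre, $\tau(\cdot,s)$ is the identity and has unipotent Jacobian. So $\tau$ is smooth there.

The map $\tau$ preserves $\mathcal G$ and the coordinates $x_\beta$ with $\beta\ne\alpha$. It multiplies $1+\pi^px_\alpha$ by $1+\pi^ps$. The translation principle applies. ∎

### 4.2. Phases at scale $z$

Fix $z\in K$ with $0<|z|<1$. Choose $n$ so large that $c=p^{n-1}\pi^p/z$ satisfies $|c|<|z|$. For a function $g$ on $Z$ put
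$$\Psi_g(\mathcal G)=\Psi\big(\mathcal G\otimes\mathcal K_n(1+cg)\big).$$
The second factor plays the role of $e^{ig/z}$.

Let $A$ be a finite free $O$-module, viewed as a scheme. Let $\tilde A\to A$ be étale and an isomorphism over the zero section. Let $\tilde A_z$ be the pullback of $\tilde A$ along $z:A\to A$. Its special fibre is $A_k$.

For a complex $\mathcal G$ on $\tilde A_K$, let $\mathcal G_z$ be the nearby cycles of its pullback to $\tilde A_z$. Let $\widehat{\mathcal G}_z$ be the Fourier transform of $\mathcal G_z$. Its stalk at $\varphi\in A_k^*$ is $R\Gamma_c(A_k,\mathcal G_z\otimes\mathrm{AS}(\varphi))$.

**Lemma 6.**

1. *$\Psi_{g+zh}(\mathcal G)\simeq\Psi_g(\mathcal G)\otimes\mathrm{AS}(\bar h)$.*
2. *$\Psi_{g_1+g_2}(\mathcal G_1\boxtimes\mathcal G_2)\simeq\Psi_{g_1}(\mathcal G_1)\boxtimes\Psi_{g_2}(\mathcal G_2)$ on a product.*
3. *Let $q:Z\to Z'$ be a smooth map to a scheme or stack. If $d\bar g$ is nonzero along the fibre of $q$ at $x\in Z(k)$, then $\Psi_g(q^*\mathcal G)_x=0$.*
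4. *On $\tilde A\times A^*$ take $g=\langle\xi,x\rangle$. The stalk of $\Psi_g(\mathcal G\boxtimes\overline{\mathbb Q}_\ell)$ at $(0,\varphi)$ is the stalk of $\widehat{\mathcal G}_z$ at $\varphi$.*
5. *For $g=\sum w_ib_i$ on $\mathbb A^{2d}$, the complex $\Psi_g(\overline{\mathbb Q}_\ell)$ is nonzero and supported at the origin.*

*Proof.* (1) We have $1+cg+czh=(1+cg)(1+czh')$ with $\bar h'=\bar h$. Apply (AS).

(2) We have $(1+cg_1)(1+cg_2)=1+c(g_1+g_2+cg_1g_2)$. Since $|c|<|z|$, part (1) lets us drop the term $cg_1g_2$. Now use the Künneth formula.

(3) The map $(q,g)$ is smooth at $x$. By Künneth we reduce to the constant sheaf on $\mathbb A^1$, with $g$ the coordinate. Apply the translation principle to $\tau(x,s)=x+zs$.

(4) Blow up the ideal $(z,x_1,\dots,x_r)$, where the $x_i$ are coordinates on $A$. This does not change the generic fibre. The fibre over $(0,\varphi)$ is $\mathbb P^r_k$, with coordinates $[v_0:\dots:v_r]$. By properness, the stalk we want is the cohomology of the nearby cycles on this fibre.

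On the chart $v_0=1$ we have $x=zv$. By (1), the nearby cycles on this part of the fibre are $\mathcal G_z\otimes\mathrm{AS}(\varphi)$.

On a chart $v_i=1$ with $i\geq1$, we have $z=x_iv_0$. The substitution $\xi_i\mapsto\xi_i+sv_0$ adds $zs$ to $g$. By the translation principle, the nearby cycles vanish where $v_0=0$. This proves (4).

(5) The support statement follows from (3). By (4), the stalk at the origin is $R\Gamma_c(\mathbb A^d_k,\overline{\mathbb Q}_\ell)\neq0$. ∎

## 5. Eigensheaves oscillate only in nilpotent directions

Fix a degeneration and an eigensheaf $F$ on $\mathcal B_K$. By $\kappa$ and Serre duality, a cotangent vector at $E\in\mathcal B(k)$ is a Higgs field $\varphi\in H^0(\mathcal Y_k,\mathfrak g_E\otimes\omega)$. Call it *nilpotent* if it is nilpotent at every point of $\mathcal U_k$. This is a closed condition.

The next proposition is a version at scale $z$ of the theorem that eigensheaves have nilpotent singular support. The choice of Hecke modification comes from [AGKRRV, §20], and a pair of opposite modifications is also used in [O1, O2]. As in [Ly, Appendix A], the point is that a Hecke operator attached to a Levi subgroup loses no information.

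**Proposition 7.** *Let $Z\to\mathcal B$ be smooth, and write $E_y$ for the bundle at $y\in Z$. Let $x\in Z(k)$, and let $g$ be a function on $Z$. Suppose that $d\bar g_x$ is the pullback of a non-nilpotent Higgs field $\varphi$ on $E_x$. Then $\Psi_g(F|_Z)_x=0$.*

*Proof.* Choose $u\in\mathcal U(k)$ where $\varphi$ is not nilpotent, and a local coordinate $t$. Trivialize $E_x$ on the formal disc so that $\varphi/dt$ and a cocharacter $\lambda$ satisfy Lemma 3. Let $E'$ be the modification of $E_x$ by $t^\lambda$.

Let $P$ classify triples $(y,v,E)$, where $y\in Z$, $v\in\mathcal U$, and $E$ is a modification of $E_y$ at $v$ of exact type $\lambda$. It is smooth over $Z\times\mathcal U$, say of relative dimension $d$. The map $P\to\mathcal B\times\mathcal U$ given by $(E,v)$ is also smooth. Put $x'=(x,u,E')$.

Let $Q\to P$ be the proper map classifying a further modification $E''$ of $E$ at $v$, bounded by the type of $t^{-\lambda}$. Undoing the first modification gives a section $\delta:P\to Q$. It lies in the open Schubert cell.

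Let $\mathcal G$ on $Q_K$ be the twisted product of $F$, evaluated at $E''$, with the Satake sheaf. Its pushforward to $P_K$ is the pullback of $H_V(F)\simeq F\boxtimes V_\sigma$, for the corresponding irreducible $V$. We view $g=g(y)$ as a function on $P$ and on $Q$.

**Step 1: moving the point.** Keep $E'$ fixed, move $u$ to $u+\varepsilon$, and modify $E'$ by $(t-\varepsilon)^{-\lambda}$. Since
$$t^\lambda(t-\varepsilon)^{-\lambda}=1+\varepsilon\,d\lambda/t ,$$
this deforms $E_x$ by the polar part $d\lambda/t$. By smoothness, the deformation lifts to $Z$.

We obtain a tangent vector at $x'$ to the fibre of $P\to\mathcal B$. On it $d\bar g$ takes the value $\pm\operatorname{Res}\kappa(\varphi,d\lambda/t)$, which is nonzero by Lemma 3(3).

The sheaf $V_\sigma$ is lisse on $\mathcal U$, so it comes out of $\Psi_g$. Lemma 6(3) and properness now give
$$R\Gamma\big(Q_{x'},\Psi_g(\mathcal G)\big)=0. \tag{1}$$

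**Step 2: coordinates near $\delta(x')$.** Work étale locally near $\delta(x')$. Lift $E'':Q\to\mathcal B$ to a map $y'':Q\to Z$ that equals $y$ on $\delta(P)$. Let $w_1,\dots,w_d$ be equations for $\delta(P)$. Then
$$g(y)=g(y'')+\sum_i w_ib_i$$
for some functions $b_i$. We claim that $b(\delta(x'))=0$, and that
$$\Theta=(y'',v,w,b):Q\to Z\times\mathcal U\times\mathbb A^{2d}$$
is étale at $\delta(x')$.

Source and target are smooth over $O$ of the same dimension. A tangent vector killed by $dw$, $dy''$ and $dv$ is tangent to $\delta(P_{(x,u)})$. So it suffices to show that $b$ has a nondegenerate zero at $E'$ on the Schubert cell $P_{(x,u)}$.

Let $L=\mathfrak g[[t]]$, and let $L_E\subset\mathfrak g((t))$ be the adjoint lattice of $E\in P_{(x,u)}$. The relative tangent space of $Q/P$ at $\delta(E)$ is $L_E/(L_E\cap L)$. Differentiate the identity defining $b$ along this space. Up to sign, $\sum b_i\,dw_i$ is the functional
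$$\beta(E):\eta\mapsto\operatorname{Res}\kappa(\varphi,\eta).$$

We have $L_{E'}=\bigoplus_j t^j\mathfrak g(j)[[t]]$. So $\beta(E')=0$ by Lemma 3(1). The derivative of $\beta$ at $E'$ is the pairing
$$\bigoplus_{j>0}\frac{\mathfrak g(j)[[t]]}{t^j\mathfrak g(j)[[t]]}\ \times\ \bigoplus_{j>0}\frac{t^{-j}\mathfrak g(-j)[[t]]}{\mathfrak g(-j)[[t]]}\longrightarrow k,\qquad(\xi,\eta)\mapsto\operatorname{Res}\kappa([\varphi,\xi],\eta).$$
It is perfect by Lemma 3(2). This proves the claim.

**Step 3: conclusion.** Near $\delta(x')$ the Satake sheaf is a shifted constant sheaf. By Lemma 6(2), $\Psi_g(\mathcal G)$ is there, up to shift, the pullback under $\Theta$ of
$$\Psi_g(F|_Z)\boxtimes\overline{\mathbb Q}_\ell\boxtimes\Psi_{\sum w_ib_i}(\overline{\mathbb Q}_\ell).$$

By Lemma 6(5), this vanishes where $w\neq0$. So it vanishes on a punctured neighbourhood of $\delta(x')$ in $Q_{x'}$. Its stalk at $\delta(x')$ is therefore a direct summand of (1), and is zero. That stalk is $\Psi_g(F|_Z)_x$ tensored with a nonzero complex. ∎

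## 6. Growing a ball

In this section the coefficients are a finite field $\mathbb F$ of characteristic $\ell$.

Let $A'$ be a finite free $O$-module with a linear action $*$ of $\mathbb G_m$ whose weights are positive. Let $\tilde A'\to A'$ be étale and an isomorphism over the zero section. Let $M$ be a constructible complex on $\tilde A'_K$. For $0<|z|<1$, define $M_{*z}$ on $A'_k$ as in §4.2, using $x\mapsto z*x$ in place of $x\mapsto zx$.

**Lemma 8.** *Suppose that every $M_{*z}$ is $\mathbb G_m$-equivariant. Then the stalk of $\Psi M$ at the origin of the special fibre has the same cohomology as the stalk of $M$ at the origin of the generic fibre.*

*Proof.* We use Berkovich's étale cohomology. Let $D$ and $D^\circ$ be the closed and open unit polydiscs.

First let $\mathcal G$ be constructible on the generic fibre of an étale neighbourhood of $A'_k$. The comparison theorem [Be2, §§4–5] identifies the cohomology of $\Psi\mathcal G$ on an open subset of $A'_k$ with the cohomology of $\mathcal G$ on its preimage in $D$. Apply it to $A'_k$ and to $A'_k\setminus0$. This gives
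$$R\Gamma(A'_k,\Psi\mathcal G)=R\Gamma(D,\mathcal G),\qquad i_0^!\Psi\mathcal G=R\Gamma_c(D^\circ,\mathcal G).$$

Verdier duality commutes with $\Psi$ by [HS], and with analytification by the comparison theorem [Be1, §7.5]. Apply the second formula to the dual of $\mathcal G$, and use Poincaré duality on $D^\circ$ [Be1, §7.3]. We find that the natural map
$$(\Psi\mathcal G)_0\to R\Gamma(D^\circ,\mathcal G) \tag{2}$$
is an isomorphism. This statement is étale local at the origin, so it also applies to $M$.

For $r=|z|\in(0,1)$ put $D_r=z*D$ and $D_r^\circ=z*D^\circ$. Put $D_0=\{0\}$. These sets lie in $D^\circ$, which we identify with the residue polydisc of the origin in $\tilde A'$. Fix $i$, and consider the finite groups $C_r=H^i(D_r,M)$ for $0\le r<1$.

Each $D_r$ is compact, and the larger polydiscs form a basis of its neighbourhoods. By [Be1, §4.3],
$$C_r=\varinjlim_{r'>r}C_{r'}.$$

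For $r>0$, the complex $M_{*z}$ is equivariant for a contracting action. So restriction from $R\Gamma(A'_k,M_{*z})$ to the stalk at the origin is an isomorphism. By (2), this says that $C_r\to H^i(D_r^\circ,M)$ is an isomorphism. The smaller closed polydiscs exhaust $D^\circ_r$, and finiteness gives the Mittag-Leffler condition. Hence
$$C_r=\varprojlim_{r'<r}C_{r'}.$$

By Kashiwara's lemma [KS, Proposition 1.12.6], a projective system indexed by an interval with these two properties has bijective transition maps. Therefore
$$H^i\big((\Psi M)_0\big)=H^i(D^\circ,M)=\varprojlim_{r<1}C_r=C_0=H^i(M_0).\qquad∎$$

## 7. Proof of Theorem B

### The chart

Let $E_0$ be the $G$-bundle induced from $\rho(\omega)$. Its adjoint bundle is $\bigoplus\mathfrak g_i\otimes\omega^i$. Both fibres of $\mathcal Y$ are reduced and connected, and $\omega$ is ample. So the cohomology of each $\omega^i$ is free over $O$ and commutes with base change. Put
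$$A=H^1(\mathcal Y,\mathfrak g_{E_0})=\bigoplus_{i\le1}A_i,\qquad A_i=\mathfrak g_i\otimes H^1(\mathcal Y,\omega^i),\qquad A'=\bigoplus_{i\le0}A_i .$$

Choose a versal deformation of the $T$-bundle $\rho(\omega)$ over a smooth pointed $O$-scheme $\tilde A_0$ with tangent space $A_0$. After shrinking, choose an étale map $\tilde A_0\to A_0$ that is an isomorphism over the zero section and the identity on tangent spaces there. Put
$$\tilde A'=\tilde A_0\times\prod_{i<0}A_i,\qquad\tilde A=A_1\times\tilde A' .$$

Choose disjoint sections of $\mathcal U$ meeting every component of $\mathcal Y_k$. Represent bases of the groups $H^1(\omega^i)$ by Laurent series along these sections. After shrinking $\tilde A_0$, identify the deformed $T$-bundle with $\rho(\omega)$ on their formal neighbourhood. Reglue the induced $G$-bundle by the ordered product of root-group elements given by a point of $\bigoplus_{i\ne0}A_i$.

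This defines a map $a:\tilde A\to\mathcal B$. It factors through $[\tilde A/T]$, and it induces the identity of $A$ on tangent spaces at the origin. So $a$ is smooth at the origin. By $T$-invariance it is smooth along $A_1$. On $A_1$ it is the family of §2.2.

For $0<|z|<1$, write $F_z$ for $(a^*F)_z$. The dual space $A_k^*$ is the space of Higgs fields on $E_{0,k}$.

### Step 1: nilpotent support and finite coefficients

Apply Proposition 7 to the function $\langle\xi,x\rangle$ on a neighbourhood of $(0,\varphi)$ in $\tilde A\times A^*$. Its differential at that point is $\varphi$. Together with Lemma 6(4), this gives:

**(N)** For every $z$ with $0<|z|<1$, the complex $\widehat F_z$ is supported on nilpotent Higgs fields.

This is the only use of the eigen-property. The functor $F\mapsto\widehat F_z$ is t-exact up to shift, so (N) passes to the perverse cohomology sheaves of $F$. Since $m$ is additive, we may assume that $F$ is perverse.

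Restrict to a quasi-compact open substack of $\mathcal B$ containing the image of $a$. Choose a torsion-free perverse lattice in $F$ there. Its reduction $\bar F$ is perverse over a finite field $\mathbb F$, which we may assume contains the $p$-th roots of unity.

Reduction preserves Euler characteristics of stalks. So $m(\bar F)=m(F)$ and $m(\Psi\bar F)=m(\Psi F)$. Also, $\widehat{\bar F}_z$ is a shifted perverse sheaf whose stalks have Euler characteristic zero on the open set of non-nilpotent fields. A nonzero perverse sheaf has nonzero Euler characteristic at a general point of its support. Hence $\bar F$ satisfies (N).

From now on we write $F$ for $\bar F$.

### Step 2: equivariance under automorphisms

Let $\mathcal N$ be the group of global sections of the twist of $N$ by $\rho(\omega)$. As a scheme it is $\prod_{\alpha>0}H^0(\omega^{\mathrm{ht}\,\alpha})$. The group $H=T\ltimes\mathcal N$ is a smooth closed subgroup of $\mathrm{Aut}(E_0)$, of relative dimension $h^0(\mathfrak g_{E_0})$.

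We claim that the pullbacks of $F_z$ to $H_k\times A_k$, by the projection and by the linear action, are isomorphic.

For this step, restrict $\tilde A$ to the smooth locus of $a$. Put $R=\tilde A\times_{\mathcal B}\tilde A$. Its projections $p_1,p_2$ are smooth of relative dimension $h^0(\mathfrak g_{E_0})$. By dimension, $H$ is open and closed in each $p_i^{-1}(0)$. After shrinking $R$, both fibres equal $H$.

Let $\mathcal I$ be the ideal of $H$ in $R$. The pullback of $\tilde A_z$ along either $p_i$ is then
$$R_z=\operatorname{Spec}\mathcal O_R[\mathcal I/z].$$
So $R_z$ has two smooth maps to $\tilde A_z$, and the two pullbacks of $F$ agree.

The special fibre of $R_z$ is the normal bundle of $H_k$ in $R_k$. Trivialize it by $dp_1$. The two maps become the projection and the action $H_k\times A_k\to A_k$. Since $\Psi$ commutes with smooth pullback, the claim follows. The same statement then holds for $\widehat F_z$ and the dual action.

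### Step 3: Kostant's theorem gives homogeneity

The functional $f=\sum x_\alpha$ on $A_1$ is an element of $\mathfrak g_{-1}$ as in (K). Let $w\in\mathbb G_m$ act on $\mathfrak g$ by $w\cdot\mathrm{Ad}\,\rho(w)$. This action fixes $f$ and preserves $f+\mathfrak b$.

The affine space $f+A_k'^*$ is the space of sections over $\mathcal Y_k$ of the twist of $f+\mathfrak b$ by $\omega$ through this action. Twisting (K) and taking sections gives
$$f+A_k'^*\simeq\mathcal N_k\times\big(f+H^0(\mathcal Y_k,\mathfrak v_\omega)\big).$$

For a nilpotent field, the component in $H^0(\mathfrak v_\omega)$ vanishes on $\mathcal U_k$. It is then zero, because $\mathcal Y_k$ is reduced and $\mathcal U_k$ is dense. So the nilpotent fields in $f+A_k'^*$ form the single closed orbit $\mathcal N_k\cdot f\simeq\mathcal N_k$. This orbit is $\mathbb G_m$-stable.

By (N) and Step 2, the restriction of $\widehat F_z$ to $f+A_k'^*$ is a constant complex on this orbit, extended by zero. In particular it is $\mathbb G_m$-equivariant.

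The corresponding action on $A'$ is
$$w*x=w^{1-i}x\qquad(x\in A_i,\ i\le0).$$
Its weights are positive.

### Step 4: conclusion

Put $M=\mathrm{Wh}(a^*F)$, a complex on $\tilde A'_K$.

The element $\rho(z)\in T(K)$ carries $(x_1,z*x')$ to $(zx_1,zx')$. So the pullbacks of $a^*F$ under these two rescalings are isomorphic. By base change and Lemma 5,
$$M_{*z}\simeq q_!\big(F_z\otimes\mathrm{AS}(f)\big).$$

The Fourier transform of the right side is the restriction of $\widehat F_z$ to $f+A_k'^*$. By Step 3 and Fourier inversion, $M_{*z}$ is equivariant for $*$. Lemma 8 therefore gives
$$\chi\big((\Psi M)_0\big)=\chi(M_0).$$

We evaluate both sides on the basis of §2.2. Since $\chi_c(\mathbb A^1_K,\mathcal K_1(1+\pi^px))=0$, we have $\chi(M_0)=m(F)$. Next, by Lemma 5 and the smoothness of $a$ along $A_1$,
$$(\Psi M)_0=R\Gamma_c\big(A_{1,k},(\Psi F)|_{A_1}\otimes\mathrm{AS}(f)\big).$$
Its Euler characteristic is $m(\Psi F)$. Hence $m(\Psi F)=m(F)$. ∎

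## 8. Proof of Theorem A

### 8.1. Adjoint groups

Take the degeneration of Proposition 4 and the perverse eigensheaf $F$ of Proposition 2. By Lemma 1, $\Psi F$ is a perverse eigensheaf on $\mathrm{Bun}_G(\mathcal Y_k)$. By Theorem B, $m(\Psi F)=\pm1$. So $\Psi F\ne0$.

The normalization of $\mathcal Y_k$ is $X\sqcup X$, and it is an isomorphism over $U\sqcup U$. For large $n$, the ideal of $nS\sqcup nS$ lies in the conductor. It is then also an ideal on $\mathcal Y_k$, and it defines a finite subscheme $\Sigma$.

By Milnor patching, a $G$-bundle on $\mathcal Y_k$ trivialized over $\Sigma$ is the same as a pair of $G$-bundles on $X$ trivialized over $nS$. Forgetting the trivialization gives a smooth surjection
$$\mathrm{Bun}_{G,nS}\times\mathrm{Bun}_{G,nS}\to\mathrm{Bun}_G(\mathcal Y_k),$$
compatible with modifications on the first copy of $U$.

Pull back $\Psi F$, pass to a suitable smooth chart $Z$ of the second factor, and shift. We get a perverse sheaf $\mathcal F$ on $\mathrm{Bun}_{G,nS}\times Z$. It has the eigen-property in the first variable, and a nonzero stalk at some closed point $(E,b)$.

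It remains to remove $Z$ while keeping perversity. Let $t$ be a local coordinate on $Z$ vanishing at $b$. The nearby and vanishing cycle functors of $t$, suitably shifted, preserve perversity. They commute with smooth pullback, proper pushforward, and external product with a complex on a fixed $k$-scheme. So they preserve the eigen-structure.

The restriction of $\mathcal F$ to $t=0$ lies in an exact triangle with these two complexes. Hence at least one of them is nonzero at $(E,b)$. Replace $\mathcal F$ by that one, and $Z$ by $\{t=0\}$. After $\dim Z$ steps we have the required sheaf on $\mathrm{Bun}_{G,nS}$.

### 8.2. Reductive groups

For tori, Theorem A is ramified geometric class field theory, due to Rosenlicht, Lang and Deligne; see [Gu]. The level can always be raised by smooth pullback. Taking external products therefore proves the theorem for
$$G'=G_{\rm ad}\times G/G_{\rm der}.$$

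The central isogeny $G\to G'$ is étale, because $p\nmid|W|$. The fundamental group of the affine curve $U$ has cohomological dimension at most 1. So $\sigma$ lifts along the dual isogeny $\check G'\to\check G$.

Let $F'$ be a nonzero perverse eigensheaf for a lift. Hecke functors shift the degree by arbitrary elements of $\pi_1(G')$. The eigen-property therefore forces $F'$ to be nonzero in every degree, and in particular in degree zero.

The map $\mathrm{Bun}_{G,nS}\to\mathrm{Bun}_{G',nS}$ is étale. Its image contains all points of degree zero, because such bundles lift to $G$ and level structures lift along an étale isogeny. It identifies the Schubert varieties for $G$ with the corresponding ones for $G'$. So pullback intertwines the Hecke functors through $\mathrm{Rep}(\check G)\to\mathrm{Rep}(\check G')$.

The pullback of $F'$ is a nonzero perverse Hecke eigensheaf for $\sigma$. ∎

## References

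- [AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, *The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support*, arXiv:2010.01906.
- [Be1] V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS 78 (1993).
- [Be2] V. Berkovich, *Vanishing cycles for formal schemes*, Invent. Math. 115 (1994).
- [BGR] S. Bosch, U. Güntzer, R. Remmert, *Non-Archimedean Analysis*, Springer, 1984.
- [Fa] J. Færgeman, *Motivic realization of rigid G-local systems on curves and tamely ramified geometric Langlands*, arXiv:2405.18268.
- [FM] J. Fresnel, M. Matignon, *Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valué complet ultramétrique*, Ann. Mat. Pura Appl. 145 (1986).
- [FR] J. Færgeman, S. Raskin, *Non-vanishing of geometric Whittaker coefficients for reductive groups*, arXiv:2207.02955.
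- [Fr] E. Frenkel, *Lectures on the Langlands program and conformal field theory*, arXiv:hep-th/0512172.
- [Ga] M. Garuti, *Prolongement de revêtements galoisiens en géométrie rigide*, Compositio Math. 104 (1996).
- [GR] D. Gaitsgory, S. Raskin, *Geometric Langlands in positive characteristic from characteristic zero*, arXiv:2508.02237.
- [Gu] Q. Guignard, *On the ramified class field theory of relative curves*, Algebra Number Theory 13 (2019).
- [He] J. Heinloth, *Coherent sheaves with parabolic structure and construction of Hecke eigensheaves for some ramified local systems*, arXiv:math/0302210.
- [HNY] J. Heinloth, B. C. Ngô, Z. Yun, *Kloosterman sheaves for reductive groups*, Ann. of Math. 177 (2013).
- [HS] D. Hansen, P. Scholze, *Relative perversity*, arXiv:2109.06766.
- [KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.
- [KY] M. Kamgarpour, L. Yi, *Geometric Langlands for hypergeometric sheaves*, arXiv:2006.10870.
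- [Ly] S. Lysenko, *Geometric theta-lifting for the dual pair $GSp_{2n}$, $GSO_{2m}$*, arXiv preprint, February 2008.
- [MW] C. Mœglin, J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes p-adiques*, Math. Z. 196 (1987).
- [NT] D. Nadler, J. Taylor, *The Whittaker functional is a shifted microstalk*, preprint, 2022.
- [O1] OpenAI, *Restricted geometric Langlands, generic Ramanujan and Arthur parameters*, result 014, github.com/openai/math, 2026.
- [O2] OpenAI, *Constructible tame Hecke eigensheaves in positive characteristic*, preprint, same repository, October 2026.
- [O3] OpenAI, *Tame Hecke eigensheaves with several marked points*, preprint, same repository, October 2026.
- [Ri] S. Riche, *Kostant section, universal centralizer, and a modular derived Satake equivalence*, Math. Z. 286 (2017).
- [Ro] F. Rodier, *Modèle de Whittaker et caractères de représentations*, Lecture Notes in Math. 466 (1975).
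- [SOS] T. Sekiguchi, F. Oort, N. Suwa, *On the deformation of Artin–Schreier to Kummer*, Ann. Sci. ÉNS 22 (1989).
- [Yu] Z. Yun, *Epipelagic representations and rigid local systems*, Selecta Math. 22 (2016).
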